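# Marked length spectrum rigidity for hyperbolic cone-manifolds in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed, locally CAT(−1) hyperbolic cone-manifold of any dimension is determined by its marked length spectrum among all compact, geodesically complete, locally CAT(−1) spaces. The same holds for piecewise hyperbolic pseudomanifolds.

## 1. Introduction

Burns and Katok [BK] conjectured that a closed negatively curved manifold is determined by its marked length spectrum. The same problem is open for compact, geodesically complete, locally CAT(−1) spaces; see [CL] and, for its formulation on the boundary at infinity, [Bi2].

**Previous results.** For surfaces, rigidity is due to Otal [O1] and Croke [Cr]. It was extended to cone surfaces by Hersonsky–Paulin [HP], Bankovic–Leininger [BL] and Constantine [Co], and to certain 2-complexes by Constantine–Lafont [CL] and Wu [Wu]. In dimension at least three, the main results are these.

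* Rigidity holds if one space is locally symmetric. The other may be a negatively curved manifold (Hamenstädt [Ha], using [BCG]), or a CAT(−1) space when the upper curvature bounds match (Bourdon [Bo2]).
* Rigidity holds for Riemannian metrics that are conformal (Katok [Ka]) or sufficiently close (Guillarmou–Lefeuvre [GL]).
* In general, the universal covers are isometric up to an additive error log 2 (Biswas [Bi1]).

There is also a rigidity theorem for the combinatorial $\ell^1$ metric on cube complexes (Beyrer–Fioravanti [BF]).

**The new result.** A *closed hyperbolic pseudomanifold* of dimension $n$ is a connected finite complex of geodesic hyperbolic simplices, glued by isometries, in which every simplex lies in an $n$-simplex and every $(n-1)$-simplex lies in exactly two $n$-simplices. Closed hyperbolic cone-manifolds are of this form. Locally CAT(−1) examples include the Gromov–Thurston branched covers with their singular metrics [GT] and the Charney–Davis strict hyperbolizations of closed triangulated manifolds [CD].

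**Theorem.** *Let $M$ be a locally CAT(−1) closed hyperbolic pseudomanifold of dimension $n\ge2$. Let $N$ be any compact, geodesically complete, locally CAT(−1) length space. Every isomorphism $\pi_1M\to\pi_1N$ that preserves the marked length spectrum is induced, up to conjugation, by an isometry $M\to N$.*

Nothing is assumed about the dimension or regularity of $N$, or about its closeness to $M$. Geodesic completeness is necessary, since one could attach an interval to $M$.

To my knowledge, for $n\ge3$ the theorem is new even when $N$ is also a hyperbolic cone-manifold. It also gives the first globally rigid negatively curved metrics on closed manifolds of these dimensions that are not locally symmetric. Bourdon's theorem requires complete hyperbolic planes, which the universal cover of $M$ need not contain. The theorem does not settle the smooth Burns–Katok conjecture, and it does not cover complexes $M$ that branch in codimension one.

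**Method.** We share a focus on nonsingular geodesics with the strategy of Loving [Lo], which builds on Duchin–Leininger–Rafi [DLR]. On a flat cone surface, the lengths of twisted products $\alpha^m\beta$ detect whether $\alpha$ can be pushed sideways off the cone points. The metric is then recovered from the nonsingular geodesics alone.

We evaluate the cross ratio, a limiting length defect of twisted products, next to nonsingular geodesics, where it measures sideways displacement. Loving's recovery step is two-dimensional. We recover the metric by showing that the correspondence between geodesics of $M$ and $N$ can neither contract sideways displacements (§5) nor expand them (§§6–7). We also use Hopf's argument, and a tail estimate in the spirit of Sinai–Chernov [SC].

## 2. The boundary

Let $X,Y$ be the universal covers of $M,N$, and let $\Gamma$ be the common fundamental group. Both spaces are proper and CAT(−1). In both, every segment extends to a *line*, meaning a unit-speed geodesic defined on $\mathbb R$. For $X$ this is [BH, II.5.10]. The group $\Gamma$ is non-elementary hyperbolic, and we identify $\partial X=\partial Y=Z$ equivariantly. The letter $C$ denotes constants depending only on the two actions.

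In either space, choose Busemann functions $\beta_a$, decreasing towards $a$ and continuous in $a\in Z$. For $a\ne b$ put
$$k(a,b)=\min(\beta_a+\beta_b),\quad G_z(a,b)=\beta_a(z)+\beta_b(z)-k(a,b),\quad E_z=e^{G_z}-1 .$$
Thus $G_z(a,b)$ is twice the Gromov product. It vanishes exactly when $z$ is on the line $(a,b)$. Two lines $\gamma,\gamma'$ coming from $a$ are *synchronized* if $\beta_a\circ\gamma=\beta_a\circ\gamma'$.

We use the following standard facts [Bo1, BH]. The last two follow from comparison for triangles with an ideal vertex.

* **(C1)** $\rho_z=e^{-G_z/2}$ is a metric on $Z$, and the Gromov product extends continuously to the boundary.
* **(C2)** Along a geodesic, $f=e^{\beta_a}$ satisfies $f''\ge f$ as a distribution.
* **(C3)** For synchronized lines, $e^{-t}\sinh\big(d(\gamma(t),\gamma'(t))/2\big)$ is nondecreasing.

Extending segments gives
$$d(z,z')=\max_a|\beta_a(z)-\beta_a(z')|.\tag{1}$$
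If $\gamma,\gamma'$ are synchronized lines from $a$, and $\gamma'$ ends at $b'$, then
$$e^{-2t}E_{\gamma(t)}(a,b')\ \text{ is nondecreasing},\tag{2}$$
$$d(\gamma(0),\gamma'(0))\le\sqrt E+E,\qquad\text{where }E=E_{\gamma(0)}(a,b').\tag{3}$$
For (2), note that by (C2) and (C3), $E_{\gamma(t)}(a,b')$ is a convex function of $e^{2t}$ with limit $0$ at $0$. For (3), let $z^*$ be the projection of $z=\gamma(0)$ to $\gamma'$. By (C2), both $\beta_a(z)-\beta_a(z^*)$ and $\beta_{b'}(z)-\beta_{b'}(z^*)$ are at least $\log\cosh d(z,z^*)$. Their sum is $\log(1+E)$. Hence $d(z,z^*)\le\sqrt E$ and $d(z^*,\gamma'(0))\le E$.

Define the cross ratio
$$\begin{aligned}[a,c;b,b']&=k(c,b')-k(a,b')-k(c,b)+k(a,b)\\&=G_z(a,b')+G_z(c,b)-G_z(a,b)-G_z(c,b').\end{aligned}\tag{4}$$
It is the length defect of twisted products, by a formula going back to Otal [O2]. If $g,h\in\Gamma$ have four distinct fixed points and $\ell$ denotes translation length, then
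$$\lim_{m\to\infty}\big(\ell(g^mh^m)-m\ell(g)-m\ell(h)\big)=[g^-,h^-;h^+,g^+].$$
Indeed, the attracting points $p$ of $g^mh^m$ and $p'=h^mp$ of $h^mg^m$ tend to $g^+$ and $h^+$, and
$$\ell(g^mh^m)=\big(\beta_p(h^{-m}z)-\beta_p(z)\big)+\big(\beta_{p'}(g^{-m}z)-\beta_{p'}(z)\big).$$
The first term is $d(z,h^mz)-G_z(g^+,h^-)+o(1)$, whereas $m\ell(h)=d(z,h^mz)-G_z(h^+,h^-)+o(1)$. The second term is similar.

The pairs $(g^-,g^+)$ are dense in $Z^2$, so $X$ and $Y$ have the same cross ratio. Put $\Delta=k^X-k^Y$. Then $\frac12(\Delta(a,b)+\Delta(a,c)-\Delta(b,c))$ is a continuous function of $a$ alone. Adding it to $\beta_a^Y$, we arrange that
$$k^X=k^Y.$$
The function $k$ determines the constants $\beta_{ga}\circ g-\beta_a$. Therefore
$$D_{x,y}(a)=\beta_a(y)-\beta_a(x)\qquad(x\in X,\ y\in Y)$$
is invariant under the diagonal action of $\Gamma$. Moreover,
$$D_{x,y}(a)+D_{x,y}(b)=G_y(a,b)-G_x(a,b).\tag{5}$$

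For a line $\gamma$ from $a$ to $b$ in $X$, let $\hat\gamma$ be the line from $a$ to $b$ in $Y$ with $\beta_a\circ\hat\gamma=\beta_a\circ\gamma$. Then also $\beta_b\circ\hat\gamma=\beta_b\circ\gamma$. The map
$$F(\gamma)=\hat\gamma(0)$$
is continuous, equivariant, and unchanged by reversing $\gamma$. By cocompactness, $|D_{\gamma(0),F(\gamma)}|\le C$. So (1) and (C3) give, for synchronized lines and $T\ge0$,
$$d(\gamma(T),\gamma'(T))\le1\ \Longrightarrow\ d(F(\gamma),F(\gamma'))\le Ce^{-T}.\tag{6}$$
Our goal is to show that $F(\gamma)$ depends only on $\gamma(0)$.

## 3. Nonsingular geodesics

Let $\Sigma$ be the $(n-2)$-skeleton of $X$. Then $X_0=X\setminus\Sigma$ is a hyperbolic manifold, dense in $X$. Put $\delta(x)=\min(1,d(x,\Sigma))$.

We use the upper half-space $\mathbb H=\mathbb R^{n-1}\times(0,\infty)$, with
$$o=(0,1),\quad\sigma_p(t)=(p,e^{-t}),\quad\alpha_t(p,h)=e^{-t}(p,h),\quad u_v(p,h)=(p+v,h).$$
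Its Busemann functions are $B_\infty=-\log h$ and $B_q=\log\big((|p-q|^2+h^2)/h\big)$. They satisfy $\min(B_\infty+B_q)=0$ and $\min(B_q+B_{q'})=\log|q-q'|^2$.

A *frame* $\omega$ is a germ at $o$ of a local isometry $\mathbb H\to X_0$. Continuing it along segments from $o$ gives a local isometry $\omega:V_\omega\to X_0$ on a maximal star-shaped open set. It preserves distances on convex subsets, because local geodesics of $X$ are geodesics. If $g\in\operatorname{Isom}\mathbb H$ and $go\in V_\omega$, then $\omega g$ is a frame.

Haar measure induces a finite measure $\mu$ on the space $\Omega$ of frames modulo $\Gamma$. Each partially defined map $\omega\mapsto\omega g$ is injective and preserves $\mu$.

Let $\gamma_\omega=\omega\circ\sigma_0$, defined until it meets $\Sigma$. Call $\omega$ *regular* if $\gamma_\omega$ is defined on all of $\mathbb R$, and then write $F(\omega)=F(\gamma_\omega)$. This function is continuous on the set of regular frames.

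Each ball $B(x,\delta(x))$ is isometric to a hyperbolic ball. So continuation along $\sigma_0$ extends $\omega$ to a local isometry on the *tube*
$$\bigcup_tB\big(\sigma_0(t),\delta(\gamma_\omega(t))\big).$$
The extensions agree on overlaps, since each nonempty intersection of two balls is convex and meets $\sigma_0$ between the centres. Any convex subset of the tube containing $o$ lies in $V_\omega$.

**Lemma 1.** *Almost every frame is regular. For all $i\in\mathbb Z$ and $\eta>0$,*
$$\mu\{\omega:\ \delta(\gamma_\omega(t))\le\eta\text{ for some }t\in[i,i+1]\}\le C\eta.\tag{7}$$
*For almost every $\omega$ there is $\eta>0$ with $\delta(\gamma_\omega(t))\ge\eta e^{-|t|/2}$ for all $t$.*

We call such a frame *$\eta$-tempered*, or simply *tempered*.

*Proof.* The $2\eta$-neighbourhood of the $(n-2)$-skeleton of $M$ has volume $O(\eta^2)$. A geodesic that comes $\eta$-close to $\Sigma$ during $[0,1]$ is $2\eta$-close at one of the $O(1/\eta)$ times $0,\eta,2\eta,\dots$. This proves (7) for $i=0$. Letting $\eta\to0$ and using invariance of $\mu$ gives regularity and the general case. The last assertion follows from Borel–Cantelli. ∎

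## 4. A criterion for rotation invariance

Fix a unit vector $\xi\in\mathbb R^{n-1}$. Let $r_\theta$ rotate the plane $\mathbb R\xi\times(0,\infty)$ about $o$ through the angle $\theta$, fixing the normal directions, with $r_\theta(0)=\tan(\theta/2)\xi$. For $0<\theta<\pi/2$, let $\Delta_\theta$ be the closed filled triangle with vertices $o,\infty,r_\theta(0)$.

**Lemma 2.** *Let $f$ be a measurable map from frames to a separable metric space. Suppose that for each $\xi$ and $\theta$, we have $f(\omega r_\theta)=f(\omega)$ for almost every $\omega$ with $\Delta_\theta\cup r_\pi\Delta_\theta\subset V_\omega$. Then $f$ is almost everywhere invariant under the group $SO(n)$ of rotations about $o$.*

*Proof.* Fix $\xi$. An *obstacle* of $\omega$ is a pair $(\varphi,t)$ such that $\gamma_{\omega r_\varphi}$ first meets $\Sigma$ at the positive time $t$. Let $N_i(\omega)$ count the obstacles with $t\in[i,i+1]$.

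Given such an obstacle and small $\eta$, let $t'\ge0$ be the first time at which $\delta(\gamma_{\omega r_\varphi}(t'))=2\eta$. Then $t'\in[i-1,i+1]$. If $|s-\varphi|\le\eta e^{-i-1}$, the geodesic $\gamma_{\omega r_s}$ stays in the tube of $\omega r_\varphi$ during $[0,t']$, and $\delta(\gamma_{\omega r_s}(t'))\le3\eta$. Hence
$$2e^{-i-1}N_i(\omega)\le\liminf_{\eta\to0}\frac1\eta\Big|\Big\{s:\min_{[i-1,i+1]}\delta\circ\gamma_{\omega r_s}\le3\eta\Big\}\Big|.$$
By (7) and Fatou's lemma, the right side has integral at most $C$. So for almost every $\omega$ the obstacles $(\varphi_j,t_j)$ are countable and $\sum e^{-2t_j}<\infty$. The numbers $c_j=\coth t_j-1$ are then summable. Fix such an $\omega$.

Consider a point of $\Delta_\theta$ at distance $t$ from $o$, whose direction makes the angle $\psi$ with the nearer side through $o$. In the Klein model one reads off
$$\sin(\theta/2+\psi)\le\coth t\,\sin(\theta/2).$$
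For small $\theta$, uniformly in $t\ge\delta(\omega(o))$, this gives $\psi\le(\coth t-1)\theta$. Therefore $\Delta_\theta\cup r_\pi\Delta_\theta\subset V_{\omega r_s}$ unless some obstacle *blocks* $s$, meaning that
$$\varphi_j\in[s-c_j\theta,s]\cup[s+\theta,s+\theta+c_j\theta]\pmod\pi .$$
Choose $J$ with $\sum_{j>J}c_j<1/4$. In any arc of length less than $\pi$, the obstacles with $j>J$ block a set of measure at most $\theta/2$.

We may assume that $f$ takes values in $\{0,1\}$. Put $g(s)=f(\omega r_s)$ and let $\theta\to0$ along a fixed sequence. By Fubini, we may assume that $g(s+\theta)=g(s)$ for almost every unblocked $s$.

Let $s_0<s_1$ be Lebesgue points of $g$ in a short arc avoiding $\varphi_1,\dots,\varphi_J$ modulo $\pi$. Then
$$|g(s_1)-g(s_0)|=\lim_{\theta\to0}\frac1\theta\Big|\int_{s_0}^{s_1}\big(g(s+\theta)-g(s)\big)\,ds\Big|\le\frac12 .$$
So $g$ is almost everywhere constant on that arc.

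Now let $\varphi$ be one of the finitely many excluded directions. For small $\theta$, no $s\in(\varphi-\theta,\varphi)$ is blocked by an obstacle with $j\le J$. At least half of this interval is therefore unblocked, and the constants on the two sides of $\varphi$ agree.

Thus $f$ is invariant under every $r_s$. As $\xi$ varies, these rotations generate $SO(n)$. ∎

Let $S_v=\{(sv,h):0\le s\le1,\ h\ge1\}$. This strip is convex.

**Lemma 3.** *The flow $\omega\mapsto\omega\alpha_t$ is ergodic on each component of $\Omega$.*

*Proof.* Let $f$ be bounded and flow-invariant. If $S_v\subset V_\omega$, then $(\omega u_v)\alpha_{-t}=(\omega\alpha_{-t})u_{e^{-t}v}$ for $t\ge0$. Hence
$$\int_{\{S_v\subset V_\omega\}}|f(\omega u_v)-f(\omega)|\,d\mu\le\int|f(\omega u_{e^{-t}v})-f(\omega)|\,d\mu,$$
where the last integral is over the domain of its integrand. It tends to $0$ as $t\to\infty$, by continuity of translations in $L^1$. So $f(\omega u_v)=f(\omega)$ for almost every $\omega$ with $S_v\subset V_\omega$. The same applies to the invariant function $\omega\mapsto f(\omega r_\pi)$.

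For $v=\tan(\theta/2)\xi$, the triangle $\Delta_\theta$ contains $S_v$ and $r_\theta r_\pi S_{-v}$. Also $r_\theta r_\pi u_{-v}r_\pi=u_v\alpha_s$, where $e^{-s}=1+|v|^2$. So for almost every $\omega$ with $\Delta_\theta\subset V_\omega$,
$$f(\omega r_\theta)=f(\omega u_v\alpha_s)=f(\omega).$$
By Lemma 2, $f$ is $SO(n)$-invariant. Rotations and the flow generate the Lie algebra of $\operatorname{Isom}\mathbb H$, so all distributional derivatives of $f$ vanish. ∎

## 5. Displacements are not contracted

Let $\omega$ be tempered, with $\gamma=\gamma_\omega$ running from $a$ to $b$. For $b'\ne a$, let $\gamma'$ be the synchronized line from $a$ to $b'$. By (C3), $d(\gamma(t),\gamma'(t))=O(e^t)$ as $t\to-\infty$. So in the far past $\gamma'$ lies in the tube, where it is the image of some $\sigma_q$. Define
$$P_\omega(b')=q .$$
Geodesics in $X_0$ do not branch, so $\gamma'$ remains the image of $\sigma_q$ for as long as $\sigma_q$ stays in the tube. Note that $P_{\omega\alpha_T}=e^TP_\omega$.

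**Proposition 4.** *For almost every $\omega$ and every $b'\ne a$,*
$$E_{F(\omega)}(a,b')\ge|P_\omega(b')|^2.\tag{8}$$

*Proof.* Suppose not. Then for some $\lambda<1$, a positive measure set of frames admit $b'$ with $E_{F(\omega)}(a,b')<\lambda|P_\omega(b')|^2$. Choose $\varepsilon>0$ with
$$\lambda(1+\varepsilon)^2<1-2\varepsilon-\varepsilon^2.$$
By a countable covering, there are $v\ne0$ and a positive measure set $A$ of frames for which $b'$ can also be chosen with $|P_\omega(b')-v|<\varepsilon|v|$. These sets are projections of Borel sets, hence measurable. We may assume that $A$ lies in one component of $\Omega$.

Let $r=r_\pi$ for $\xi=v/|v|$. On the boundary, $r(q)=q^*/|q|^2$, where $q^*$ is the reflection of $q$ in $\xi^\perp$. The set
$$A_T=\{\omega:\ \omega\alpha_T\in A,\ \omega r\alpha_T\in A\}$$
has measure $\mu(A\cap Ar\alpha_{2T})$. By Lemma 3 and the mean ergodic theorem, this stays bounded away from $0$ along a sequence $T\to\infty$. So, for a fixed $\eta>0$, there are $\eta$-tempered frames $\omega\in A_T$ with $T$ arbitrarily large.

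Take such a frame. Put $x=\omega(o)$, $y=F(\omega)$ and $\theta=e^{-T}|v|$. We obtain $b',c\in Z$ such that $q=P_\omega(b')$ and $q'=P_{\omega r}(c)$ lie within $\varepsilon\theta$ of $e^{-T}v$. By (2), both $E_y(a,b')$ and $E_y(c,b)$ are at most $\lambda(1+\varepsilon)^2\theta^2$. Computing (4) in $Y$ gives
$$[a,c;b,b']\le2\lambda(1+\varepsilon)^2\theta^2.\tag{9}$$

Now compute in $X$, on the ball $\mathcal B=B(o,\eta/10)$. The rays from $\mathcal B$ to $\infty$ and to $0$ lie in the tube. So on $\mathcal B$, up to additive constants,
$$\beta_a\circ\omega=B_\infty,\qquad\beta_b\circ\omega=B_0 .$$
For large $T$, the lines $(a,b')$ and $(c,b)$ cross $\omega(\mathcal B)$ along the images of $(\infty,q)$ and $(\bar c,0)$, where $\bar c=r(q')$. Up to additive constants we have
$$\beta_{b'}\circ\omega\ge B_q,\qquad\beta_c\circ\omega\ge B_{\bar c}\qquad\text{on }\mathcal B,$$
with equality on those lines. Indeed, $\beta_a+\beta_{b'}$ is minimal on $(a,b')$, so $\beta_{b'}\circ\omega\ge-B_\infty$ with equality on $\sigma_q$. The functions $-B_\infty$ and $B_q$ agree to first order along $\sigma_q$. Now apply (C2) on segments issuing from $\sigma_q$, on which $e^{B_q}$ solves $f''=f$. The argument for $c$ is the same.

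As $T\to\infty$, the lines $(a,b')$ and $(c,b)$ remain in the tube for longer and longer times. So $\rho_x(b,b')$ and $\rho_x(a,c)$ tend to $0$. By (C1) and (3), the line $(c,b')$ meets $\omega(\mathcal B)$ for large $T$. All four minima in (4) are then attained in this ball, and the additive constants cancel. Hence
$$[a,c;b,b']\ge\log\frac{|\bar c-q|^2}{|\bar c|^2}\ge\log\big(1-2\langle(q')^*,q\rangle\big)\ge\log\big(1+2(1-2\varepsilon-\varepsilon^2)\theta^2\big).$$
This contradicts (9) for small $\theta$. ∎

Property (8) depends only on the line $\gamma_\omega$. Call a tempered frame *good* if (8) holds for both this line and its reverse. Almost every frame is good.

## 6. Pushing a geodesic sideways

We now use geodesic completeness of $Y$ to turn (8) into an upper bound. For a frame $\omega$, put
$$\tau_\theta(\omega)=\inf\{t\ge0:\ \delta(\gamma_\omega(t))\le6\theta+\theta^{5/4}e^t\}.$$

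Let $v\in\mathbb R^{n-1}$ have small norm $\theta>0$. Put $\bar c=-v/\theta^2$, and let $\Lambda$ be the geodesic of $\mathbb H$ from $\bar c$ to $0$. On the half of $\Lambda$ ending at $0$, the point of height $h$ is $w_h=(-sv,h)$ with $0\le s\le2h^2$. Let $R_v$ be the filled triangle with vertices $o,w_1,0$. Each point of $R_v$ lies within $2\theta e^{-t}$ of $\sigma_0(t)$, where $e^{-t}$ is the smaller of its height and $1$.

**Lemma 5.** *For each $\eta>0$, the following holds for all sufficiently small $\theta=|v|$. Let $\omega$ be good, with $\delta(\gamma_\omega(t))\ge\eta e^{t/2}$ for $t\le0$, and suppose $R_v\subset V_\omega$. Then there is a line $\gamma'$ synchronized with $\gamma_\omega$, with endpoint $b'$, such that for $0\le T\le\tau_\theta(\omega u_v)$,*
$$|P_\omega(b')-v|\le\theta e^{-T}+\theta^{5/4},\tag{10}$$
$$d(F(\omega),F(\gamma'))\le\theta+2\theta e^{-T}+3\theta^{5/4}.\tag{11}$$
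*If $\omega u_v$ is regular, then*
$$d(F(\omega),F(\omega u_v))\le\theta+3\theta^{5/4}+Ce^{-\tau_\theta(\omega u_v)}.\tag{12}$$

*Proof.* Let $\gamma=\gamma_\omega$ run from $a$ to $b$. Put $x=\gamma(0)$, $y=F(\omega)$ and $\gamma_v=\gamma_{\omega u_v}$. For $t\le0$ we have $\delta(\gamma_v(t))\ge\frac\eta2e^{t/2}$. The region
$$U=\{(p,e^{-t}):\ t\le0,\ |p|e^t<\tfrac\eta4e^{t/2}\}$$
lies in the tubes about both $\sigma_0$ and $\sigma_v$, and the two tube maps agree on it.

*Step 1: construction of $\gamma'$.* Put $h_0=\theta^{-1/2}$ and $w=w_{h_0}$. The segment $[w,w_1]$ lies in $U$, and $[w_1,0)$ lies in $R_v$. So $[w,0)$ maps to a ray of $X$ from a point $\tilde w$ to $b$. Extend this ray backwards to a line $(c,b)$. Applying (8) to the reverse of $\gamma$ gives
$$E_y(c,b)\ge|\bar c|^{-2}=\theta^2.\tag{13}$$
Both $\beta_a$ and $\beta_c$ drop by at least $\log h_0-1$ from $x$ to $\tilde w$. So $\rho_x(a,c)\le C\theta^{1/2}$. Since $|D_{x,y}|\le C$, also $\rho_y(a,c)\le C\theta^{1/2}$.

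In $Y$, extend the geodesic from $c$ through $y$ to a line $(c,b')$. By (C1), $\rho_y(a,b')\ge1-C\theta^{1/2}$. Let $\gamma'$ be the synchronized line from $a$ to $b'$ in $X$. Put $q=P_\omega(b')$ and $E=E_y(a,b')$. By (8),
$$|q|^2\le E\le C\theta^{1/2}.$$
The point $y$ lies on both $(a,b)$ and $(c,b')$, so (4) and (13) give
$$e^{[a,c;b,b']}\ge(1+E)(1+\theta^2).\tag{14}$$

*Step 2: the cross ratio in $X$.* Call $T\ge0$ *admissible* if $\gamma_v$ is defined on $[0,T]$ and
$$\delta(\gamma_v(t))>|q-v|e^t+4\theta\qquad(0\le t\le T).$$
The time $0$ is admissible. Let $T$ be admissible, and put $z=\sigma_q(T)$.

Write $w=(p,h_0)$, so that $|p|\le2$. Put $A=h_0^2-e^{-2T}-|q-p|^2$. The circular arc $[w,z]$ has initial direction $(2h_0(q-p),-A)$. Its point of height $h$ has horizontal distance at most $h^2|q-p|/A\le4\theta h^2$ from $q$. We draw two conclusions.

First, the point of $[w,z]$ of height $e^{-t}$ lies within $|q-v|e^t+4\theta e^{-t}$ of $\sigma_v(t)$. For $-\log h_0\le t\le0$, this is at most $C\theta^{1/4}e^{t/2}$. So $[w,z]$ and $\sigma_q((-\infty,T])$ lie in the tube about $\sigma_v$. It follows that $d(\tilde w,\gamma'(T))\le d(w,z)$.

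Second, the direction of $\Lambda$ at $w$ is given by the same formula with $q=0$ and $T=\infty$. So the angle $\psi$ between $[w,z]$ and $\Lambda$ satisfies $\psi\le C\theta^{1/2}(|q|+\theta)$. Writing $d=d(w,z)$, we get
$$B_{\bar c}(z)-B_{\bar c}(w)=\log(\cosh d+\cos\psi\sinh d)\ge d-\psi^2.$$

Additive constants do not affect the cross ratio, so we may normalize $\beta_a(\gamma(t))=t$ and $\beta_c(\tilde w)=B_{\bar c}(w)$. Evaluating at $\gamma'(T)\in(a,b')$ gives
$$k(c,b')-k(a,b')\le\beta_c(\gamma'(T))-T\le\log\big(|q-\bar c|^2+e^{-2T}\big)+\psi^2 .$$
Taking the limit of $\beta_c-\beta_a$ along the image of $\Lambda$ towards $b$ gives
$$k(c,b)-k(a,b)=\log|\bar c|^2 .$$
Therefore
$$e^{[a,c;b,b']}\le1+2\langle q,v\rangle+\theta^2|q|^2+\theta^2e^{-2T}+C\theta(|q|+\theta)^2 .$$
Combining this with (14) and $E\ge|q|^2$, we obtain
$$(E-|q|^2)+|q-v|^2\le\theta^2e^{-2T}+C\theta(|q|+\theta)^2.\tag{15}$$

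*Step 3: conclusion.* Taking $T=0$ in (15) shows that $|q|\le3\theta$. The last term of (15) is therefore at most $\theta^{5/2}$. For admissible $T$ this proves (10), and it gives
$$\sqrt E\le\theta+2\theta e^{-T}+2\theta^{5/4}.$$
Now (11) follows from (3).

Admissibility is an open condition. Suppose $0<T\le\tau_\theta(\omega u_v)$ and all smaller times are admissible. Passing to the limit in (10) gives
$$|q-v|e^T+4\theta\le5\theta+\theta^{5/4}e^T<\delta(\gamma_v(T)).$$
So $T$ is admissible. Hence all times up to and including $T=\tau_\theta(\omega u_v)$ are admissible. At that time $d(\gamma'(T),\gamma_v(T))\le1$, and (12) follows from (6) and (11). ∎

## 7. Displacements are not expanded

**Proposition 6.** *Fix a unit vector $\xi$, and write $\omega_s=\omega u_{s\xi}$. For almost every $\omega$ and every $L>0$ with $S_{L\xi}\subset V_\omega$,*
$$d(F(\omega_s),F(\omega_{s'}))\le|s-s'|$$
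*whenever $s,s'\in[0,L]$ and both frames are regular.*

*Proof.* For tempered $\omega$, the condition on $L$ is open. So it suffices to treat a fixed rational $L$. Define
$$W_\theta(\omega)=\tau_\theta(\omega)e^{-\tau_\theta(\omega)}+\sum_{i\ge0}(i+1)\,\mathbf 1\{\delta(\gamma_\omega(t))\le2\theta e^{-t}\text{ for some }t\in[i,i+1]\}.$$
We have $\tau_\theta\le\frac54\log(1/\theta)$. By (7), $\mu\{\tau_\theta\in[i,i+1]\}\le C(\theta+\theta^{5/4}e^i)$. Applying (7) to the second term as well gives
$$\int W_\theta\,d\mu\le C\theta+C\theta^{5/4}\log^2(1/\theta)\le C\theta .$$
For a positive integer $m$, note that
$$W_\theta(\omega)<m\ \Longrightarrow\ \delta(\gamma_\omega(t))>2\theta e^{-t}\text{ for all }t\ge m.\tag{16}$$

Continuing $\omega^{-1}$ along all paths in $X_0$ produces countably many developed $n$-simplices in $\mathbb H$. Let $\mathcal L$ be the family of totally geodesic subspaces spanned by their faces of dimension at most $n-2$.

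Almost every $\omega$ with $S_{L\xi}\subset V_\omega$ has the following properties.

1. The frame $\omega$ is tempered, and $\omega_s$ is good for almost every $s\in[0,L]$.
2. There are $K<\infty$ and a sequence $\theta\to0$ along which $\int_0^LW_\theta(\omega_s)\,ds\le K\theta$.
3. The plane $\mathbb R\xi\times(0,\infty)$ misses the members of $\mathcal L$ of dimension less than $n-2$. It meets each other member in at most one point, and no vertical line contains two distinct such points.

Property 1 follows from Fubini's theorem and property 2 from Fatou's lemma. Property 3 is a countable collection of general position conditions, because moving $\omega$ locally moves $\mathcal L$ by an isometry.

Fix such an $\omega$, and take $\theta$ from the sequence in property 2. Write $\gamma_s=\gamma_{\omega_s}$, and put $f(s)=F(\omega_s)$ when $\omega_s$ is regular. By temperedness and compactness, there is one $\eta>0$ with $\delta(\gamma_s(t))\ge\eta e^{t/2}$ for all $s\in[0,L]$ and $t\le0$.

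*Step 1: the two sides of a singular geodesic.* Suppose $\gamma_\varphi$ meets $\Sigma$ at time $t_0>0$. By property 3, it meets the interior of an $(n-2)$-simplex and is not tangent to it. The developed simplex and $\sigma_{\varphi\xi}$ span a vertical hyperplane $\langle p-\varphi\xi,\nu\rangle=0$. By property 3 again, we can choose its unit normal $\nu$ with $\langle\xi,\nu\rangle>0$.

Near this point of $\Sigma$, the adjacent $n$-simplices are wedges glued cyclically around the face. So $\omega$ continues over each of the two small open half-balls at $\sigma_{\varphi\xi}(t_0)$ bounded by the hyperplane. Each continuation extends isometrically to the closed half-ball, and so prolongs $\gamma_\varphi$ as a geodesic into $X_0$. By property 3, neither prolongation meets $\Sigma$ again. Call the resulting lines $\gamma^\pm$.

Use tubes along the remaining parts of these lines. For each $m$ there is then $\varepsilon>0$ such that $\omega$ continues, as a local isometry into $X_0$, over each half-cylinder
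$$Q_m^\pm=\{(p,h):\ |p-\varphi\xi|<\varepsilon,\ \pm\langle p-\varphi\xi,\nu\rangle>0,\ h>e^{-m-1}\}.$$
As $p\to\varphi\xi$, the images of the vertical lines $\sigma_p$ in $Q_m^\pm$ converge to $\gamma^\pm$ on $(-\infty,m]$.

It follows that $f$ has one-sided limits $F(\gamma^\pm)$ at $\varphi$. It also follows that the closed set
$$\mathcal S_m=\{s\in[0,L]:\ \gamma_s\text{ meets }\Sigma\text{ by time }m\}$$
is discrete, hence finite.

*Step 2: there are no jumps.* We show that $F(\gamma^-)=F(\gamma^+)$ when $0<\varphi<L$. Put $T=t_0/2$ and $\kappa=(1-e^{-T})/2$, and fix an integer $m>K/\kappa$. By properties 1 and 2, for each small $\theta$ there is $s\in(\varphi-\kappa\theta,\varphi)$ with $\omega_s$ good and $W_\theta(\omega_s)<m$.

Take $v=\theta\nu$. For small $\theta$, the part of $u_{s\xi}R_v$ above height $e^{-m-1}$ lies in $Q_m^-$. By (16), the part below height $e^{-m}$ lies in the tube about $\sigma_{s\xi}$. The two continuations agree on the overlap, since both are continuations along $\gamma_s$. Hence $R_v\subset V_{\omega_s}$. Also $\tau_\theta(\omega_su_v)\ge T$ for small $\theta$, because $T<t_0$.

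Lemma 5 gives a line $\gamma'$ with $d(F(\gamma_s),F(\gamma'))\le4\theta$. In the past, $\gamma'$ is the image of $\sigma_{s\xi+q}$, and by (10),
$$\langle s\xi+q-\varphi\xi,\nu\rangle\ge-\kappa\theta+\theta-\theta e^{-T}-\theta^{5/4}>0 .$$
So $\gamma'$ passes on the positive side of the singularity. As $\theta\to0$, we have $\gamma_s\to\gamma^-$ and $\gamma'\to\gamma^+$. Continuity of $F$ proves the claim.

*Step 3: the Lipschitz bound.* Fix $m$. Let $[s_0,s_1]\subset[0,L]\setminus\mathcal S_m$, with $\omega_{s_0}$ and $\omega_{s_1}$ regular. The function $\delta(\gamma_s(t))$ has a positive lower bound on $[s_0,s_1]\times[0,m]$. So for small $\theta$, we have $\tau_\theta(\omega_s)\ge m$ on this interval. We claim that for almost every $s\in[s_0,s_1-\theta]$,
$$d(f(s),f(s+\theta))\le\theta+3\theta^{5/4}+\frac Cm\big(W_\theta(\omega_s)+W_\theta(\omega_{s+\theta})\big).\tag{17}$$
If $W_\theta(\omega_s)<m$, then $R_{\theta\xi}$ lies in the tube of $\omega_s$, by (16) and the lower bound just noted. In that case (17) follows from (12). Otherwise it follows from (6) with $T=0$.

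The function $g(s)=d(f(s_0),f(s))$ is bounded, and it is continuous at $s_0$ and $s_1$. Hence
$$d(f(s_0),f(s_1))=\lim_{\theta\to0}\frac1\theta\int_{s_0}^{s_1-\theta}\big(g(s+\theta)-g(s)\big)\,ds .$$
By (17) and property 2, any finite family of disjoint intervals of this kind satisfies
$$\sum d(f(s_0),f(s_1))\le\sum(s_1-s_0)+2CK/m .$$
Given regular $s<s'$, let the intervals fill up the finitely many components of $[s,s']\setminus\mathcal S_m$. By Step 2, the distances across the gaps tend to $0$. So $d(f(s),f(s'))\le s'-s+2CK/m$. Now let $m\to\infty$. ∎

## 8. Proof of the theorem

**Lemma 7.** *Fix $\xi$ and $0<\theta<\pi/2$. For almost every $\omega$ with $\Delta_\theta\subset V_\omega$, the forward endpoint $b'$ of $\gamma_{\omega r_\theta}$ satisfies $D_{\omega(o),F(\omega)}(b')\le0$.*

*Proof.* Put $L=\tan(\theta/2)$, and keep the notation $\omega_s,\gamma_s$. We may assume that $\omega_0$, $\omega_L$ and almost every $\omega_s$ are regular. We may also assume that Proposition 6 holds for $\omega_s\alpha_t$ whenever $s,t$ are rational and $\sigma_{s\xi}(t)$ is interior to $\Delta_\theta$.

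For regular $\omega_s$ and $\sigma_{s\xi}(t)\in\Delta_\theta$, define
$$\iota(\sigma_{s\xi}(t))=\hat\gamma_s(t).$$
This map is isometric on vertical lines. In the interior of the triangle, Proposition 6 gives
$$d\big(\iota(s\xi,h),\iota(s'\xi,h)\big)\le|s-s'|/h,$$
first for rational $\log h$ and then for all $h$. So $\iota$ extends to a locally Lipschitz map on the interior.

Take nearby points $z=(s\xi,h)$ and $z'=(s'\xi,h')$ with $h\le h'$, and put $z''=(s'\xi,h)$. The points $\iota z$ and $\iota z''$ lie on one horosphere about the common backward endpoint $a$. The point $\iota z'$ lies on the ray from $\iota z''$ to $a$. Comparison for the triangle $(\iota z,\iota z'',a)$ gives
$$d(\iota z,\iota z')\le(1+o(1))\,d(z,z')\qquad\text{as }d(z,z')\to0 .$$
Since $\Delta_\theta$ is convex, $\iota$ is 1-Lipschitz. It extends to the closed triangle. By continuity of $F$ at regular frames, the defining formula still holds on the two vertical sides.

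The line $\gamma_L$ ends at $b'$. With $x=\omega(o)$ and $y=\iota(o)=F(\omega)$, we get
$$\beta_{b'}(y)\le\beta_{b'}(\hat\gamma_L(t))+d(o,\sigma_{L\xi}(t))=\beta_{b'}(\gamma_L(t))+d(x,\gamma_L(t)).$$
The right side tends to $\beta_{b'}(x)$ as $t\to\infty$. ∎

Now consider frames with $\Delta_\theta\cup r_\pi\Delta_\theta\subset V_\omega$. Put $x=\omega(o)$ and $y=F(\omega)$, and let $\gamma_{\omega r_\theta}$ run from $a'$ to $b'$. Lemma 7, applied to $\omega$ and $\omega r_\pi$, shows that almost surely
$$D_{x,y}(a')\le0,\qquad D_{x,y}(b')\le0 .$$
By (5), their sum is $G_y(a',b')\ge0$. So all three numbers vanish, which says that $F(\omega r_\theta)=F(\omega)$.

By Lemma 2, for almost every $x\in X_0$ there is $y\in Y$ such that $F(\gamma)=y$ for almost every initial direction of a line $\gamma$ with $\gamma(0)=x$. We claim that $D=D_{x,y}$ vanishes on all of $Z$.

It vanishes at the endpoints of those lines. Given $b\in Z$, choose such lines whose directions at $x$ converge to the direction opposite to $[x,b)$. A subsequential limit of their forward endpoints is a point $a$ with $D(a)=0$ and $x\in(a,b)$. By (5), $D(b)\ge0$. Thus $D\ge0$ on $Z$.

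Next, extend $[y,b)$ to a line $(c,b)$ in $Y$. By (5), $D(b)+D(c)=-G_x(c,b)\le0$. So $D(b)=0$, as claimed.

By (1), the point $y$ is unique, and $x\mapsto y$ preserves distances on a dense subset of $X$. It extends to an isometric embedding $\Phi:X\to Y$ with $\beta_a\circ\Phi=\beta_a$ for all $a\in Z$. This embedding is equivariant, because $D$ is $\Gamma$-invariant. By (5), it maps each line $(a,b)$ of $X$ onto the line $(a,b)$ of $Y$. Every point of $Y$ lies on a line, so $\Phi$ is onto. It descends to the required isometry $M\to N$. ∎
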